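\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Pb}{\mathbf P}
\newcommand{\eps}{\epsilon}
\newcommand{\sca}[1]{\langle#1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Per}{Per}
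\DeclareMathOperator{\Jac}{Jac}

\begin{document}

\title{Equilibrium states of arbitrary endomorphisms of $\P^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be any holomorphic endomorphism of $\P^k$ of algebraic degree $d\ge2$. Let $\phi$ be a Dini continuous weight whose equilibrium states all have entropy larger than $(k-1)\log d$, for instance one with oscillation smaller than $\log d$. We prove that the equilibrium state is unique and Bernoulli, and that it describes the distribution of all periodic points which are not extremely degenerate. The weighted preimages of every point outside an algebraic set equidistribute to the conformal measure. For H\"older weights we obtain a spectral gap. This removes the genericity assumption from a theorem of Bianchi and Dinh and enlarges its class of weights. Examples show that the entropy threshold and, in the logarithmic scale, the regularity are optimal.
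\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\noindent{\bf Notation.}
We equip $\P^k$ with the Fubini--Study form $\omega$ and the chordal distance $\dist([a],[b])=\|a\wedge b\|/(\|a\|\|b\|)\le 1$. Balls are denoted by $B(x,r)$, and $\dist(\cdot,\varnothing):=1$. For a real function $g$, we write $\Omega(g):=\sup g-\inf g$ and $m(g,r):=\sup\{|g(x)-g(y)|:\dist(x,y)\le r\}$. The sign $\lesssim$ hides a multiplicative constant, and the value of $C$ may change from line to line.

The map $f$ has algebraic degree $d\geq2$, critical set $C_f$, and postcritical set $PC_f:=\bigcup_{n\ge1}f^n(C_f)$. Its measure of maximal entropy is $\mu$, and $J:=\supp\mu$. We set
\[
h_*:=(k-1)\log d,\qquad S_ng:=g+g\circ f+\dots+g\circ f^{n-1}.
\]
The Bowen ball $B_n(x,\eta)$ is the set of $y$ with $\dist(f^jy,f^jx)<\eta$ for $0\le j\le n$. A set is $(n,\eta)$-separated if none of its points lies in such a ball centred at another one. The natural extension consists of the full orbits $\hat x=(x_n)_{n\in\mathbb Z}$, with the shift $\hat f$. An invariant probability measure $\nu$ has entropy $\Ent(\nu)$ and lift $\hat\nu$.

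\section{Introduction and results}

Let $f$ be a holomorphic endomorphism of $\P^k$ and let $\phi$ be a \emph{weight}, i.e., a real continuous function on $\P^k$. The \emph{pressure} $P(\phi)$ is the supremum of $\Ent(\nu)+\sca{\nu,\phi}$ over the invariant probability measures, and the maximizers are the \emph{equilibrium states}. The \emph{transfer operator} is
\[
\Ll g(x)=\Ll_\phi g(x):=\sum_{y\in f^{-1}(x)}e^{\phi(y)}g(y),
\]
with preimages counted with multiplicity. A \emph{conformal measure} is a probability measure which is an eigenvector of $\Ll^*$.

For H\"older weights, the theory in dimension 1 goes back to Przytycki \cite{Prz} and Denker--Urba\'nski \cite{DU}. In higher dimension, Urba\'nski--Zdunik \cite{UZ} treated H\"older weights of small oscillation under a genericity assumption on $f$, see also \cite{SUZ}. To our knowledge the strongest results so far are those of Bianchi--Dinh \cite{BD1,BD2}. They assume that the local degrees of $f$ satisfy

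\medskip\noindent
{\bf (A)}\qquad $\displaystyle\lim_{n\to\infty}\frac1n\log\max_{a\in\P^k}\deg(f^n,a)=0$,

\medskip\noindent
that $\Omega(\phi)<\log d$, and that $\phi$ is $\log^q$-continuous for some $q>2$, meaning $m(\phi,r)\lesssim(1+|\log r|)^{-q}$. Under these hypotheses, \cite[Th.\,1.1]{BD1} gives a unique equilibrium state, which is K-mixing, the equidistribution of preimages, and that of a suitable subset of the repelling periodic points. A spectral gap is obtained in \cite{BD2}. It is indicated in \cite{BD1} that, with further conditions on $\phi$, the method extends to maps whose totally invariant exceptional set does not meet $J$.

We make no assumption on $f$. We ask that $\phi$ be \emph{Dini continuous}, i.e., $\sum_nm(\phi,e^{-n})<\infty$, which holds for $\log^q$-continuous weights with $q>1$. We replace the bound on the oscillation by

\medskip\noindent
{\bf (H)}\qquad every equilibrium state of $\phi$ has entropy larger than $(k-1)\log d$.

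\medskip\noindent
An equilibrium state has entropy at least $k\log d+\sca{\mu,\phi}-\max\phi$. So {\bf (H)} holds when $\Omega(\phi)<\log d$, and also for weights of arbitrarily large oscillation. For H\"older weights on a Julia set in $\P^1$, it is the usual hyperbolicity condition, see \cite{IR}.

Let $\Per_n$ be the set of all fixed points of $f^n$ at which no eigenvalue of $Df^n$ is closer to $1$ than $\exp(-e^{\sqrt n})$. Our main result is the following.

\begin{theorem}\label{t:main}
Let $f$ be any endomorphism of $\P^k$ of algebraic degree $d\ge2$. Let $\phi$ be a Dini continuous weight satisfying {\bf (H)}, and set $\lambda:=e^{P(\phi)}$.
\begin{enumerate}
\item The weight $\phi$ has a unique equilibrium state $\mu_\phi$. Its support is $J$, it is K-mixing and mixing of all orders, and its natural extension is Bernoulli.
\item There are a proper algebraic set $E$ with $f(E)\subset E$, which is empty under {\bf (A)}, a conformal measure $m_\phi$ with eigenvalue $\lambda$, and a continuous function $\rho>0$ on $\P^k\setminus E$, such that $\mu_\phi=\rho m_\phi$ and, for every continuous $g\colon\P^k\to\R$,
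\[
\lambda^{-n}\Ll^ng\to\sca{m_\phi,g}\rho\quad\text{locally uniformly on }\P^k\setminus E.
\]
With $V:=1-\log\dist(\cdot,E)$, we have $\rho\lesssim V^k$, and $m_\phi$ is the only conformal measure for which $V^k$ is integrable.
\item We have
\[
\lim_{n\to\infty}\lambda^{-n}\sum_{y\in\Per_n}e^{S_n\phi(y)}\delta_y=\mu_\phi .
\]
The same holds if only the repelling points of $\Per_n\cap J$ are kept.
\end{enumerate}
\end{theorem}

Under {\bf (A)} we have $V=1$, so Theorem \ref{t:main} contains \cite[Th.\,1.1]{BD1}. Assertion (3) includes an upper bound for the weighted number of periodic points, whose absence is pointed out in \cite[Sec.\,4.3]{BD1}. We do not know whether the condition on the eigenvalues can be dropped.

A uniqueness statement survives without {\bf (H)}. Call an ergodic measure \emph{expanding} if all its Lyapunov exponents are strictly positive.

\begin{theorem}\label{t:exp}
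Let $f$ be any endomorphism as above and $\phi$ any Dini continuous weight. Then the restriction of $(f,\phi)$ to $J$ has at most one expanding equilibrium state, and the support of such a state is $J$. In particular, $\phi$ has at most one ergodic equilibrium state on $\P^k$ with entropy larger than $(k-1)\log d$.
\end{theorem}

Pinheiro--Varandas \cite{PV} proved a result of this type for H\"older weights and strongly transitive non-flat maps. Our proof adapts an argument of Ledrappier \cite{Led}, used for rational maps by Dobbs \cite{Dob}.

\begin{theorem}\label{t:gap}
In Theorem \ref{t:main}, assume that $\phi$ is $\gamma$-H\"older. There is a Banach space $\Hc$ of continuous functions on $\P^k\setminus E$, containing $1$ and $\rho$, on which $\Ll$ and the multiplication by $\gamma$-H\"older functions are bounded, such that $|g|\lesssim\|g\|_\Hc V^{2k+1}$ and
\[
\|\lambda^{-n}\Ll^ng-\sca{m_\phi,g}\rho\|_\Hc\lesssim\beta_0^n\|g\|_\Hc\qquad(g\in\Hc)
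\]
for some $\beta_0<1$. In particular, $\mu_\phi$ is exponentially mixing and satisfies the central limit theorem for H\"older observables.
\end{theorem}

The hypotheses and the presence of $E$ are justified by the following examples.

\begin{proposition}\label{p:sharp}
Let $k\geq1$.
\begin{enumerate}
\item For every $d\geq 2$, there are $f$ and a smooth weight with $\Omega(\phi)=\log d$ whose equilibrium states all have entropy at least $(k-1)\log d$ and are not unique.
\item There are $f$ and smooth weights of arbitrarily small oscillation for which $\rho$ is unbounded and the conformal measure is not unique.
\item For every $\tau>0$, there are $f$ satisfying {\bf (A)} and a $\log^1$-continuous weight with $\Omega(\phi)<\tau$ having two ergodic equilibrium states.
\end{enumerate}
\end{proposition}

Let us describe the method. Without {\bf (A)}, the functions $\lambda^{-n}\Ll^n1$ need not be uniformly bounded, so the sup-norm estimates of \cite{BD1} are not available. We instead join a point $x$ to a fixed base point by one well-chosen arc, and match their preimages by lifting this arc. A length--area argument shows that, at depth $n$, all the matched pairs are exponentially close, with roughly $V(x)d^{(k-1)n}$ exceptions. By {\bf (H)} and H\"older's inequality, so few points carry an exponentially small weight. The same hypothesis shows that backward orbits drift away from $E$. These two facts suffice for a contraction argument in a weighted space.

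The use of area to control inverse branches comes from Lyubich and Briend--Duval, see \cite{BrD2}. Our matching is related to the geometric coding trees of \cite{PUZ,Dup}. The sets $E$ and their \L ojasiewicz inequalities are due to Dinh--Sibony \cite{DS2}. The drift and contraction arguments are modelled on those for Markov chains \cite{MT}.

\medskip\noindent
{\bf Outline of the paper.}
Section \ref{s:count} contains the estimates on preimages. Theorem \ref{t:exp} is proved in Section \ref{s:exp}. In Section \ref{s:rho} we construct $m_\phi$ and $\rho$ and prove Theorem \ref{t:gap}. Section \ref{s:prop} completes the proof of Theorem \ref{t:main}, and Section \ref{s:ex} gives the examples.

\section{Counting and comparing preimages}\label{s:count}

\subsection{Entropy and pressure}
We use the following known facts.

\smallskip\noindent
{\bf (F1)} The entropy is upper semicontinuous on invariant measures \cite{New}. Hence equilibrium states exist, and limits of equilibrium states of $\psi_j$ are equilibrium states of $\psi$ when $\psi_j\to\psi$ uniformly.

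\smallskip\noindent
{\bf (F2)} An ergodic measure of entropy larger than $h_*$ is supported on $J$, has no mass on proper analytic sets \cite[Sec.\,1.7]{DS1}, and is expanding \cite{dT,Dup}.

\smallskip\noindent
{\bf (F3)} There is a maximal proper algebraic set $\Ec$ with $f^{-1}(\Ec)=f(\Ec)=\Ec$, and $d^{-kn}(f^n)^*\delta_x\to\mu$ for $x\notin\Ec$ \cite[Cor.\,1.4]{DS2}. Hence $\bigcup_nf^n(U)\supset\P^k\setminus\Ec$ for every open set $U$ meeting $J$.

\smallskip
By the variational principle, for every weight $\psi$, all $\eta,\gamma>0$, and every $(n,\eta)$-separated set $Y$,
\begin{equation}\label{e:sep}
\sum_{y\in Y}e^{S_n\psi(y)}\le C(\psi,\eta,\gamma)\,e^{n(P(\psi)+\gamma)}.
\end{equation}
For a compact set $F$ with $f(F)\subset F$, let $P_F$ be the pressure of $f_{|F}$, with $P_\varnothing:=-\infty$.

\begin{lemma}\label{l:pressure}
For every weight $\psi$, we have $P(\psi-s\dist(\cdot,F))\to P_F(\psi)$ as $s\to\infty$. If $\phi$ satisfies {\bf (H)}, there are $t>1$ and $c_0>0$ such that
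\begin{equation}\label{e:gap}
\tfrac1tP(t\phi)+\big(1-\tfrac1t\big)h_*\le P(\phi)-c_0 .
\end{equation}
In this case $P_F(\phi)\le P(\phi)-c_0$ whenever $F$ is a proper algebraic set.
\end{lemma}

\begin{proof}
The pressures in the first assertion are at least $P_F(\psi)$. If $F\ne\varnothing$, any limit of the corresponding equilibrium states is supported on $F$, and {\bf (F1)} gives the convergence. The case $F=\varnothing$ is trivial.

Suppose that \eqref{e:gap} fails for all $t>1$ and $c_0>0$. An equilibrium state $\nu_t$ of $t\phi$ then satisfies
\[
\tfrac1t\Ent(\nu_t)+\sca{\nu_t,\phi}+\big(1-\tfrac1t\big)h_*\ge P(\phi)\ge\Ent(\nu_t)+\sca{\nu_t,\phi},
\]
so $\Ent(\nu_t)\le h_*$. A limit $\nu$ of $\nu_t$ as $t\to1$ is an equilibrium state of $\phi$. Its entropy is $P(\phi)-\sca{\nu,\phi}=\lim(P(t\phi)-t\sca{\nu_t,\phi})\le h_*$, contradicting {\bf (H)}.

Finally, if $\Ent(\nu)\le h_*$, then $\Ent(\nu)+\sca{\nu,\phi}$ is at most the left-hand side of \eqref{e:gap}. By {\bf (F2)}, this applies to the invariant measures on $F$.
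\end{proof}

\subsection{Exceptional sets}
Fix $0<\eps\le1/2$. Define
\[
E=E_\eps:=\Big\{x:\lim_{n\to\infty}\tfrac1n\log\max_{y\in f^{-n}(x)}\deg(f^n,y)\ge\eps/2\Big\},\qquad X:=\P^k\setminus E,
\]
and $V:=1-\log\dist(\cdot,E)$. Under {\bf (A)} the set $E$ is empty. Along $\Ec$ the local degree of $f^n$ grows at least like $d^n$, so $\Ec\subset E$, and $\Ec$ lies in the critical set of an iterate. The following is proved in \cite[Sec.\,3 and Cor.\,4.4]{DS2}.

\smallskip\noindent
{\bf (F4)} The set $E$ is a proper algebraic set with $f(E)\subset E$. There are $N,M,A\geq1$ such that, with $\kappa:=e^{N\eps/2}$, if $x,x'$ are at distance more than $r$ from $E$, their fibres under $f^N$ can be listed with multiplicity so that $\dist(x_i,x_i')\le Ar^{-M}\dist(x,x')^{1/\kappa}$.

\smallskip
Since $f$ is Lipschitz and $f(E)\subset E$, we have $f^{-1}(X)\subset X$ and
\begin{equation}\label{e:V}
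V(y)\le V(f^ny)+Cn .
\end{equation}

\begin{lemma}\label{l:loj}
There is $C_0\geq1$ such that the following holds for $x\in X$, $n\ge1$, and $r_n(x):=\exp(-C_0e^{\eps n}V(x))$. If $U$ is a connected component of $f^{-n}(B(x,r_n(x)))$, then $\diam f^j(U)\le e^{-n}$ for $0\le j\le n$.
\end{lemma}

\begin{proof}
Let $K$ be connected with $f^N(K)\subset\overline B(x',e^{-s})$ and $s\ge V(x')$. By {\bf (F4)}, $K$ is covered by $d^{kN}$ balls of radius $e^{-s/\kappa+CV(x')}$. So $\diam K\le e^{-s/\kappa+C_1V(x')}$ for a constant $C_1$.

Let $p:=\lceil n/N\rceil$. By \eqref{e:V}, we have $V\le Q:=CnV(x)$ at all preimages of $x$ of order at most $pN$. Given $C_2\ge1$, set $s_0:=\kappa^pQ(C_2+C_1\kappa/(\kappa-1))$ and $s_{i+1}:=s_i/\kappa-C_1Q$. Then $s_i\ge C_2Q$ for $i\le p$. By induction, the components of $f^{-iN}(B(x,e^{-s_0}))$ have diameter at most $e^{-s_i}$. We have $s_0\lesssim e^{\eps n}V(x)$, and each $f^j(U)$ is the image of a component of $f^{-pN}(B(x,r_n(x)))$ by an iterate of order at most $pN$. As $f$ is Lipschitz, it suffices to take $C_2$, and then $C_0$, large enough.
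\end{proof}

\subsection{Counting solutions in a Bowen ball}
We recall Yomdin's theorem \cite{Yom,Buz}.

\smallskip\noindent
{\bf (F5)} For every $\gamma>0$ there is $\eta>0$ such that each $B_n(x,\eta)$ is covered by the images of at most $Ce^{\gamma n}$ smooth maps $\sigma\colon[0,1]^{2k}\to\P^k$ with $\|D(f^j\circ\sigma)\|\le1$ for $0\le j\le n$. Here $C$ is independent of $x$ and $n$.

\begin{lemma}\label{l:count}
Let $\gamma>0$, and let $\eta>0$ be small enough. Let $F\colon B_n(x,4\eta)\to\C^k$ be holomorphic with $\|F\|\le1$, and let $0<r<1/2$. Assume that, whenever $\|w\|<r$, the equation $F=w$ has at least $N$ isolated solutions in $B_n(x,2\eta)$, counted with multiplicity. Then $N\le C|\log r|^ke^{\gamma n}$, where $C$ depends only on $f,\gamma,\eta$.
\end{lemma}

\begin{proof}
We use the Chern--Levine--Nirenberg argument. Set $u:=\log(\|F\|^2+r^2)$, $\Theta:=\sum_{j=0}^n(f^j)^*\omega$, and, for $0\le i\le k$,
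\[
U_i:=B_n\big(x,2\eta(1+i/k)\big),\qquad I_i:=\int_{U_i}(dd^cu)^{k-i}\wedge\Theta^i .
\]
On the ball $\|w\|<r$, the measure $(dd^c\log(\|w\|^2+r^2))^k$ has mass independent of $r$. Hence $N\lesssim I_0$.

Take cut-off functions $\chi_i(y)=\prod_{j=0}^n\vartheta_i(\dist(f^jy,f^jx))$, with $0\le\vartheta_i\le1$, equal to $1$ on $U_i$ and compactly supported in $U_{i+1}$. The Cauchy--Schwarz inequality gives $\pm dd^c\chi_i\le Cn\Theta$. Since $|u|\lesssim|\log r|$, integration by parts yields
\[
I_i\le\int u\,dd^c\chi_i\wedge(dd^cu)^{k-i-1}\wedge\Theta^i\lesssim n|\log r|\,I_{i+1}.
\]
Finally $I_k\lesssim n^ke^{\gamma n/2}$ by {\bf (F5)}.
\end{proof}

\begin{proposition}\label{p:upper}
For every weight $\psi$, we have $\Ll_\psi^n1\lesssim V^ke^{n(P(\psi)+(k+1)\eps)}$ on $X$, with a constant independent of $n$.
\end{proposition}

\begin{proof}
Let $\gamma:=\eps/3$. Take $\eta$ as in Lemma \ref{l:count} with $m(\psi,\eta)\le\gamma$. We may assume $e^{-n}<\eta$. Let $x\in X$ and let $Y$ be a maximal $(n,\eta)$-separated subset of $f^{-n}(x)$. For $y\in Y$, a component of $f^{-n}(B(x,r_n(x)))$ which meets $B_n(y,\eta)$ lies in $B_n(y,2\eta)$, by Lemma \ref{l:loj}. It is a ramified covering of $B(x,r_n(x))$. We apply Lemma \ref{l:count} to $f^n$, read in the affine chart centred at $x$. It shows that $B_n(y,\eta)$ contains at most $C(e^{\eps n}V(x))^ke^{\gamma n}$ preimages of $x$, counted with multiplicity. We conclude by \eqref{e:sep}.
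\end{proof}

\subsection{Matching backward orbits}
Since $\mu$ has no mass on proper algebraic sets, we can fix once and for all a base point
\[
z\in J\setminus\Big(PC_f\cup\bigcup_{j\ge2}E_{1/j}\Big).
\]
From now on $\eps$ has the form $1/j$. Let $\Tc_n:=f^{-n}(z)$, and regard the sets $\Tc_n$ as disjoint. Letting $\eps\to0$ in Proposition \ref{p:upper} gives
\begin{equation}\label{e:tree}
\limsup_{n\to\infty}\tfrac1n\log\Ll_\psi^n1(z)\le P(\psi)\qquad\text{for every weight }\psi .
\end{equation}
The next result is our main tool.

\begin{proposition}\label{p:match}
For every $x\in X$ there are maps $\pi_x\colon\Tc_n\to f^{-n}(x)$, $n\geq0$, commuting with $f$, such that:
\begin{enumerate}
\item for $y\in\Tc_\ell$, the points $\pi_xy'$, with $y'\in\Tc_{\ell+n}$ and $f^ny'=y$, list $f^{-n}(\pi_xy)$ with multiplicity;
\item the set $\Sigma_n(x):=\{y\in\Tc_n:\dist(y,\pi_xy)>e^{-\eps n}\}$ has at most $CV(x)e^{n(h_*+4\eps)}$ elements, with $C$ independent of $x$ and $n$.
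\end{enumerate}
\end{proposition}

\begin{proof}
We take $\pi_z=\mathrm{id}$ and assume $x\ne z$. Choose unit vectors $\tilde z,\tilde x$ above $z,x$ whose Hermitian product is real and non-negative. Parametrize the line $L$ through $z$ and $x$ by $\Gamma(\zeta):=[\tilde z+\zeta\tilde x]$. For $\Re\zeta\ge0$ we have $\|\tilde z+\zeta\tilde x\|^2\ge1+|\zeta|^2$, and so
\begin{equation}\label{e:ends}
\dist(\Gamma(\zeta),z)\le|\zeta|,\qquad\dist(\Gamma(\zeta),x)\le|\zeta|^{-1}.
\end{equation}

Since $z\notin PC_f$, the set $L\cap PC_f$ is countable. So, for almost every $\theta\in[-\pi/2,\pi/2]$, the arc $s\mapsto\Gamma(e^{s+i\theta})$, $s\in\R$, avoids $PC_f$. For $y\in\Tc_n$, let $\Gamma_y$ be its lift by $f^n$ which tends to $y$ as $s\to-\infty$. Since $f^{-n}(x)$ is finite, $\Gamma_y$ has a limit as $s\to+\infty$, which we call $\pi_xy$. These maps commute with $f$, and (1) follows from the continuity of $a\mapsto(f^n)^*\delta_a$.

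It remains to choose $\theta$. Set $A_n(\theta):=\sum_{y\in\Tc_n}\int_\R\|\Gamma_y'(s)\|^2ds$. The coordinate $s+i\theta$ is holomorphic, so
\[
\int A_n(\theta)\,d\theta\lesssim\int_{f^{-n}(L)}\omega=d^{(k-1)n}.
\]
Thus there is $\theta$ as above with $\sum_{n\geq1}n^{-2}d^{-(k-1)n}A_n(\theta)\le C$.

Let $R_n:=Ce^{\eps n}V(x)$, with $C$ so large that $e^{-R_n}<\min(r_n(x),r_n(z))$. By \eqref{e:ends} and Lemma \ref{l:loj}, the two parts of $\Gamma_y$ where $|s|\ge R_n$ have diameter at most $e^{-n}$. So, if $n\ge3$ and $y\in\Sigma_n(x)$, the part where $|s|\le R_n$ has length $\gtrsim e^{-\eps n}$. By the Cauchy--Schwarz inequality,
\[
e^{-2\eps n}\,\#\Sigma_n(x)\lesssim R_nA_n(\theta)\lesssim V(x)e^{\eps n}n^2d^{(k-1)n}.
\]
This gives (2), the case $n\le2$ being trivial.
\end{proof}

\section{Expanding equilibrium states}\label{s:exp}

In this section $\phi$ is Dini continuous and {\bf (H)} is not assumed.

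\subsection{Subconformal measures}
A Radon measure $\sigma$ on $\P^k\setminus\Ec$ is called \emph{$\theta$-subconformal} if $\Ll^*\sigma\le\theta\sigma$ and $\sigma$ charges every open set meeting $J$. The first condition implies
\begin{equation}\label{e:image}
\sigma(f(A))\le\theta e^{-\min\phi}\sigma(A)\qquad\text{for every Borel set }A.
\end{equation}

\begin{lemma}\label{l:sub}
If $\theta\ge\limsup(\Ll^n1(z))^{1/n}$, a $\theta$-subconformal measure exists.
\end{lemma}

\begin{proof}
For $\theta<s<\theta+1$, the measure $\sigma_s:=\sum_ns^{-n}(\Ll^*)^n\delta_z$ is finite and satisfies $\Ll^*\sigma_s\le s\sigma_s$. Let $K\subset\P^k\setminus\Ec$ be compact and let $U$ be an open set meeting $J$. By {\bf (F3)}, finitely many sets $f^n(U)$ cover $K$. As in \eqref{e:image}, we get $\sigma_s(K)\le C(K,U)\sigma_s(U)$. Normalize $\sigma_s$ to have mass $1$ on a fixed open set $U_0\Subset\P^k\setminus\Ec$ meeting $J$. The normalized measures are locally bounded above on $\P^k\setminus\Ec$, and bounded below on each open set meeting $J$. Since $\Ll$ preserves the continuous functions with compact support in $\P^k\setminus\Ec$, any vague limit as $s\to\theta$ is $\theta$-subconformal.
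\end{proof}

\subsection{Inverse branches and partitions}
Let $\nu$ be expanding. Then $\log|\Jac f|$ is $\nu$-integrable, and in particular $\nu(\Ec)=0$. We recall the following from \cite{BrD1,BeD}.

\smallskip\noindent
{\bf (F6)} There is $\alpha>0$ such that, for $\hat\nu$-almost every $\hat x$, the inverse branches $f^{-n}_{\hat x}$ sending $x_0$ to $x_{-n}$ are all defined on a ball $B(x_0,r(\hat x))$ and have Lipschitz constant at most $S(\hat x)e^{-\alpha n}$. The functions $r>0$ and $S<\infty$ are measurable.

\smallskip
A finite family $\xi$ of disjoint open sets is a \emph{regular partition} if its union has full measure and $\log\dist(x,\P^k\setminus\xi(x))$ is $\nu$-integrable. Here $\xi(x)$ is the element containing $x$. By Birkhoff's theorem, this distance then decays subexponentially along almost every backward orbit. The common refinement of two regular partitions is regular. By Fubini's theorem, finite covers by balls of generic radii give regular partitions of arbitrarily small diameter.

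\begin{lemma}\label{l:part}
There is a regular partition $\Ac$ on each element of which $f$ is injective.
\end{lemma}

\begin{proof}
Embed $\P^k$ smoothly in $\R^N$ and let $h$ be a linear form of norm $1$. List $f^{-1}(f(x))$ with multiplicity and remove one copy of $x$. Let $\Pi(x)$ be the product of $|h(x)-h(x')|$ over the remaining points $x'$, and let $i(x)$ be the number of those with $h(x')<h(x)$. The function $i$ is locally constant on $\{\Pi>0\}$, and $f$ is injective on each of its level sets there. These level sets form $\Ac$.

The fibres of $f$ depend H\"older continuously on the point \cite[Prop.\,4.1]{DS2}. So $\Pi$ is H\"older, and $\dist(x,\P^k\setminus\Ac(x))\gtrsim\Pi(x)^C$. By the inverse function theorem, $\dist(x,x')\gtrsim|\Jac f(x)|$. Hence the average of $\log\Pi(x)$ over $h$ is at least $(d^k-1)\log|\Jac f(x)|-C$. It follows that $\log\Pi$ is $\nu$-integrable for almost every $h$.
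\end{proof}

\subsection{Proof of Theorem \ref{t:exp}}
A point is \emph{generic} for $\nu$ if the empirical measures of its forward orbit converge to $\nu$.

\begin{proposition}\label{p:led}
Let $\nu$ be an expanding measure supported on $J$, and let $\sigma$ be $\theta$-subconformal. Then $\Ent(\nu)+\sca{\nu,\phi}\le\log\theta$. If equality holds, $\sigma$-almost every point belongs to $\supp\nu$ and is generic for $\nu$.
\end{proposition}

\begin{proof}
{\bf Step 1: a generator.}
By {\bf (F6)} and Lemma \ref{l:part}, there are $r_0>0$ and a set $G$ with $\hat\nu(G)>0$ such that, for $\hat x\in G$, we have $\dist(x_0,\Ec)>2r_0$ and each $f^{-n}_{\hat x}(B(x_0,r_0))$ is a subset of $\Ac(x_{-n})$ of diameter at most $e^{-\alpha n}$. Let $\xi$ be a regular partition refining $\Ac$, of diameter less than $r_0$.

Let $\hat x\in G$, and let $y$ satisfy $f^jy\in\xi(x_{j-n})$ for $0\le j\le n$. The points $y$ and $f^{-n}_{\hat x}(f^ny)$ visit the same elements of $\Ac$ and have the same image under $f^n$. So they coincide, and
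\begin{equation}\label{e:star}
\dist(y,x_{-n})\le e^{-\alpha n}.
\end{equation}
Almost every orbit visits $G$ infinitely often. Hence $\nu$-almost every point is the only point of $\P^k$ with its forward $\xi$-itinerary, and $\xi$ is a generator. Let $\zeta$ be the measurable partition with atoms
\[
\zeta(\hat x):=\{\hat y:y_{-n}\in\xi(x_{-n})\text{ for all }n\ge0\},
\]
and let $\hat\nu_{\hat x}$ be the conditional measures of $\hat\nu$ on them. The partition $\zeta_n:=\hat f^{-n}\zeta$ cuts each atom according to $\xi(y_1),\dots,\xi(y_n)$, and
\begin{equation}\label{e:ent}
\int-\log\hat\nu_{\hat x}(\zeta_n(\hat x))\,d\hat\nu=n\Ent(\nu).
\end{equation}

\smallskip\noindent
{\bf Step 2: reference measures.}
The map $\hat y\mapsto y_0$ is injective on $\zeta(\hat x)$, so we can regard $\sigma$ as a measure on this atom. Define
\[
\Delta_{\hat x}(\hat y):=\exp\sum_{j\ge1}\big(\phi(y_{-j})-\phi(x_{-j})\big),\qquad Z(\hat x):=\int_{\zeta(\hat x)}\Delta_{\hat x}\,d\sigma .
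\]
For almost every $\hat x$, some $\hat f^{-n}\hat x$ is in $G$. By \eqref{e:star} and the Dini condition, the series converges uniformly on $\zeta(\hat x)$. The atom projects into $f^n(\xi(x_{-n}))\Subset\P^k\setminus\Ec$, so $Z(\hat x)<\infty$. As $\xi$ is regular, {\bf (F6)} shows that the projection contains a ball around $x_0\in J$, so $Z(\hat x)>0$.

The probability measure $\tilde\nu_{\hat x}:=Z(\hat x)^{-1}\Delta_{\hat x}\sigma$ depends only on the atom. For $\hat y\in\zeta(\hat f^n\hat x)$ we have
\[
e^{S_n\phi(y_{-n})}\Delta_{\hat x}(\hat f^{-n}\hat y)=e^{S_n\phi(x_0)}\Delta_{\hat f^n\hat x}(\hat y).
\]
Together with $(\Ll^*)^n\sigma\le\theta^n\sigma$, this gives
\[
1\ge\tilde\nu_{\hat x}(\zeta_n(\hat x))\ge\theta^{-n}e^{S_n\phi(x_0)}Z(\hat f^n\hat x)/Z(\hat x).
\]
In particular the coboundary $\log Z\circ\hat f^n-\log Z$ is bounded above. By Birkhoff's theorem and recurrence, it is integrable with integral $0$. Therefore
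\begin{equation}\label{e:ent2}
\int-\log\tilde\nu_{\hat x}(\zeta_n(\hat x))\,d\hat\nu\le n\big(\log\theta-\sca{\nu,\phi}\big).
\end{equation}

\smallskip\noindent
{\bf Step 3: conclusion.}
By Jensen's inequality on each atom, the integral in \eqref{e:ent} is at most the one in \eqref{e:ent2}. This proves the first assertion. In the case of equality, $\hat\nu_{\hat x}$ and $\tilde\nu_{\hat x}$ agree on every $\zeta_n$, for almost every $\hat x$. So the forward itinerary of $y_0$ has the same law under both measures.

Let $Y$ be the set of generic points in $\supp\nu$. Choose a Borel subset $Y'\subset Y$ of full $\nu$-measure whose points are determined by their itineraries. These itineraries form a Borel set, as the coding is injective on $Y'$. Hence $y_0\in Y'$ almost surely for $\tilde\nu_{\hat x}$, and so $\sigma(B\setminus Y)=0$ for a ball $B$ centred at a point of $J$. Since $f(Y)\subset Y$, \eqref{e:image} gives $\sigma(f^n(B)\setminus Y)=0$ for all $n$. We conclude by {\bf (F3)}.
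\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t:exp}]
All the preimages of $z$ are in $J$. So \eqref{e:tree} applied to $\phi-s\dist(\cdot,J)$ and Lemma \ref{l:pressure} give $\limsup\frac1n\log\Ll^n1(z)\le P_J(\phi)$. Let $\sigma$ be given by Lemma \ref{l:sub} with $\theta=e^{P_J(\phi)}$. If $\nu$ is an expanding equilibrium state on $J$, then $\sigma$-almost every point is generic for $\nu$, which determines $\nu$. Moreover $\supp\nu$ meets every open set meeting $J$. The last assertion follows from {\bf (F2)}.
\end{proof}

\section{Existence of the conformal measure and of the density}\label{s:rho}

From now on $\phi$ is Dini continuous and satisfies {\bf (H)}. Let $t,c_0$ be as in \eqref{e:gap}. Set $c:=c_0/4$, and fix $\eps=1/j$ with $(k+5)\eps\le2c$. This determines $E$, $X$ and $V$. Let $\Nc:=\lambda^{-1}\Ll$.

\subsection{The weight of the badly matched points}
For $x\in X$ and $y\in\Tc_n$, define $p_x(y):=\lambda^{-n}e^{S_n\phi(\pi_xy)}$. Thus $\Nc^ng(x)=\sum_{y\in\Tc_n}p_x(y)g(\pi_xy)$. H\"older's inequality gives
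\[
\sum_{y\in\Sigma_n(x)}p_x(y)\le\lambda^{-n}\big(\#\Sigma_n(x)\big)^{1-1/t}\big(\Ll_{t\phi}^n1(x)\big)^{1/t},
\]
and similarly for $p_z$ on the same set. By Propositions \ref{p:upper} and \ref{p:match} and by \eqref{e:gap},
\begin{equation}\label{e:bad}
\sum_{y\in\Sigma_n(x)}\big(p_x(y)+p_z(y)\big)\lesssim V(x)^ke^{-2cn}.
\end{equation}

We call $y\in\Tc_n$ \emph{$\ell$-good} (for $x$) if $f^{n-j}y\notin\Sigma_j(x)$ for $\ell\le j\le n$. For such a point,
\begin{equation}\label{e:good}
C_\ell^{-1}\le\frac{p_x(y)}{p_z(y)}\le C_\ell,\qquad\text{where }\log C_\ell:=\ell\,\Omega(\phi)+\sum_{j\ge0}m(\phi,e^{-\eps j})<\infty .
\end{equation}

\begin{lemma}\label{l:tail}
Let $g\ge0$ satisfy $\Nc^jg\le AV^b$ on $X$ for $0\le j\le n$. Then
\[
\sum_{y\in\Tc_n\text{ not $\ell$-good}}\big(p_x(y)g(\pi_xy)+p_z(y)g(y)\big)\le C(b)\,A\,V(x)^{k+b}e^{-c\ell}.
\]
\end{lemma}

\begin{proof}
The sum is at most
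\[
\sum_{j=\ell}^n\ \sum_{y\in\Sigma_j(x)}\big(p_x(y)\Nc^{n-j}g(\pi_xy)+p_z(y)\Nc^{n-j}g(y)\big).
\]
By \eqref{e:V}, the function $V$ is at most $C(1+j)V(x)$ at $\pi_xy$ and at $y$. Apply \eqref{e:bad}.
\end{proof}

\subsection{A Lyapunov function and the conformal measure}
By Lemma \ref{l:pressure}, there is $s_0>0$ with $P(\phi-s_0\dist(\cdot,E))\le P(\phi)-c_0+\eps$. Set $\chi:=e^{-s_0\dist(\cdot,E)}$ and $\Mc g:=\Nc(\chi g)$. Proposition \ref{p:upper} gives
\begin{equation}\label{e:M}
\Mc^n1\lesssim V^ke^{-2cn}.
\end{equation}
By \eqref{e:V} and \eqref{e:M}, the function $W:=\sum_{n\ge0}e^{cn}\Mc^n(V^{k+1})$ is continuous on $X$ and satisfies
\[
V^{k+1}\le W\lesssim V^{2k+1},\qquad\Mc W\le e^{-c}W .
\]
Since $1-\chi\le s_0\dist(\cdot,E)$, the function $(1-\chi)W$ is bounded. So $\Nc W\le e^{-c}W+C$, and by iteration
\begin{equation}\label{e:drift}
\Nc^nW\le e^{-cn}W+C\sum_{j<n}e^{-c(n-j)}\Nc^j1 .
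\end{equation}

\begin{lemma}\label{l:m}
There is a probability measure $m_\phi$ with $\Nc^*m_\phi=m_\phi$, $m_\phi(E)=0$, $\sca{m_\phi,W}<\infty$, and $\supp m_\phi=J$.
\end{lemma}

\begin{proof}
Let $a_n:=\Nc^n1(z)$. We have $\limsup a_n^{1/n}\le1$ by \eqref{e:tree}. The reverse inequality follows from Lemma \ref{l:sub} and Proposition \ref{p:led}, applied to an ergodic equilibrium state; this state is expanding and supported on $J$ by {\bf (H)} and {\bf (F2)}.

Following Patterson \cite{Pat}, choose a non-decreasing sequence $b_n\ge1$ with $b_{n+1}/b_n\to1$ and $\sum a_nb_n=\infty$. For $s>0$, define
\[
Z_s:=\sum_na_nb_ne^{-sn},\qquad m_s:=Z_s^{-1}\sum_nb_ne^{-sn}(\Nc^*)^n\delta_z .
\]
As $s\to0$, we have $Z_s\to\infty$ and hence $\Nc^*m_s-m_s\to0$. Since $b_n\lesssim e^{c(n-j)/2}b_j$ for $j\le n$, \eqref{e:drift} shows that $\sca{m_s,W}$ stays bounded. Extended by $+\infty$ on $E$, the function $W$ is lower semicontinuous. So any limit $m_\phi$ of $m_s$ has the first three properties and is supported on $J$. By \eqref{e:image}, {\bf (F3)}, and $m_\phi(\Ec)=0$, it charges every open set meeting $J$.
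\end{proof}

\begin{proposition}\label{p:bound}
We have $\Nc^n1\lesssim V^k$ and $\Nc^nW\le e^{-cn}W+CV^k$, uniformly in $n$.
\end{proposition}

\begin{proof}
By \eqref{e:drift}, only the first bound needs a proof. Let
\[
M_n:=\max_{j\le n}\,\sup_X\big(\dist(\cdot,E)\,\Nc^j1\big).
\]
This is finite and at least $M_0>0$. The identity
\[
\Nc^j1=\Mc^j1+\sum_{i<j}\Mc^i\Nc\big((1-\chi)\Nc^{j-1-i}1\big)
\]
and \eqref{e:M} give $\Nc^j1\le C_1M_nV^k$ for $j\le n$, with $C_1$ independent of $n$. Choose a compact set $K\subset X$ with $m_\phi(K)\ge1/2$, outside which $C_1V^k\dist(\cdot,E)\le1/2$. Then $M_n\le\max_{j\le n}\max_K\Nc^j1$.

Let $j\le n$ and $x\in K$. Since $\sca{m_\phi,\Nc^j1}=1$, there is $x'\in K$ with $\Nc^j1(x')\le2$. By \eqref{e:good} and Lemma \ref{l:tail}, for all $\ell,\ell'$,
\[
\Nc^j1(x)\le C_\ell\,\Nc^j1(z)+Ce^{-c\ell}M_n,\qquad
\Nc^j1(z)\le C_{\ell'}\,\Nc^j1(x')+Ce^{-c\ell'}M_n .
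\]
Choose $\ell$ with $Ce^{-c\ell}\le1/4$, then $\ell'$ with $C_\ell Ce^{-c\ell'}\le1/4$. We obtain $M_n\le2C_\ell C_{\ell'}+M_n/2$, so $M_n$ is bounded.
\end{proof}

\subsection{Convergence of the transfer operator}
Let $a:=3k+1$ and $q_x:=\min(p_x,p_z)$. For a real continuous function $g$ on $X$, define
\[
\|g\|_W:=\sup_X\frac{|g|}W,\qquad[g]_n:=\sup_{x\in X}V(x)^{-a}\sum_{y\in\Tc_n}q_x(y)\,|g(\pi_xy)-g(y)|.
\]
By Proposition \ref{p:bound}, $\|\Nc^ng\|_W\lesssim\|g\|_W$, and Lemma \ref{l:tail} applies to $W$ with $k+b=a$. Set
\[
\delta_\ell:=e^{-c\ell}+\sum_{j\ge\ell}m(\phi,e^{-\eps j}),
\]
which tends to $0$.

\begin{lemma}\label{l:LY}
For all $n,\ell\geq0$ and every continuous function $h$ on $\P^k$,
\begin{align}
[\Nc^ng]_\ell&\le[g]_{\ell+n}+C\delta_\ell\|g\|_W,\label{e:LY}\\
[hg]_\ell&\le\|h\|_\infty[g]_\ell+C\big(m(h,e^{-\eps\ell})+e^{-c\ell}\|h\|_\infty\big)\|g\|_W.\label{e:prod}
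\end{align}
If $g\ge0$ and $x\in X$, then
\begin{equation}\label{e:har}
\Nc^ng(x)\le C_\ell\big(\Nc^ng(z)+V(x)^a[g]_n\big)+CV(x)^ae^{-c\ell}\|g\|_W,
\end{equation}
and the same holds with $\Nc^ng(x)$ and $\Nc^ng(z)$ exchanged.
\end{lemma}

\begin{proof}
For $y\in\Tc_{\ell+n}$, let $\bar y:=f^ny\in\Tc_\ell$. Write $p_x(y)=u\,p_x(\bar y)$ and $p_z(y)=u'p_z(\bar y)$, and set $\tau(y):=\min(1,|\log(u/u')|)$. We have
\[
|u\,g(\pi_xy)-u'g(y)|\le\min(u,u')\,|g(\pi_xy)-g(y)|+\tau(y)\big(u|g(\pi_xy)|+u'|g(y)|\big).
\]
Multiply by $q_x(\bar y)$ and sum over $y$. The left-hand side dominates the sum defining $[\Nc^ng]_\ell$. Since $q_x(\bar y)\min(u,u')\le q_x(y)$, the first term on the right contributes at most $V(x)^a[g]_{\ell+n}$. The second contributes at most
\[
\|g\|_W\sum_y\tau(y)\big(p_x(y)W(\pi_xy)+p_z(y)W(y)\big).
\]
If $y$ is $\ell$-good, then $\tau(y)\le\delta_\ell$. So this sum is $\lesssim\delta_\ell V(x)^a$, by Proposition \ref{p:bound} for the $\ell$-good points and Lemma \ref{l:tail} for the others. This proves \eqref{e:LY}.

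For \eqref{e:prod}, we have to bound $\sum_{y\in\Tc_\ell}p_z(y)W(y)|h(\pi_xy)-h(y)|$. We split this sum in the same way, according to whether $y\in\Sigma_\ell(x)$ or not.

For \eqref{e:har}, on $\ell$-good points we use $p_x\le C_\ell q_x$, then $g(\pi_xy)\le g(y)+|g(\pi_xy)-g(y)|$ and $q_x\le p_z$. The other points are handled by Lemma \ref{l:tail}. The exchanged inequality is proved in the same way.
\end{proof}

A family $\Fc$ of continuous functions on $X$ is \emph{tame} if it is bounded for $\|\cdot\|_W$ and $\sup_{g\in\Fc}[g]_n\to0$ as $n\to\infty$. Tameness is preserved by taking sums, absolute values, and positive and negative parts. By \eqref{e:LY}, it passes from $\Fc$ to $\bigcup_j\Nc^j\Fc$. By \eqref{e:prod}, it is preserved under multiplication by a continuous function on $\P^k$.

\begin{proposition}\label{p:cv}
There is a tame function $\rho$ on $X$, with $0<\rho\lesssim V^k$, $\Nc\rho=\rho$ and $\sca{m_\phi,\rho}=1$, such that $\|\Nc^ng-\sca{m_\phi,g}\rho\|_W\to0$ uniformly on every tame family.
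\end{proposition}

\begin{proof}
Let $\Fc^+$ be a tame family of non-negative functions, and let $\tau>0$. Let $K\subset X$ be any compact set so large that $m_\phi(K)\ge1/2$ and $\int_{X\setminus K}\Nc^ng\,dm_\phi\le\tau$ for all $n$ and $g\in\Fc^+$. Such sets exist because $W$ is integrable. Apply \eqref{e:har} twice, with $\ell$ and $\ell'$ chosen successively as in Proposition \ref{p:bound}. We get $A$ and $n_0$ such that $\Nc^ng(x)\le A\,\Nc^ng(x')+\tau$ for $x,x'\in K$, $g\in\Fc^+$, and $n\ge n_0$. Integrating in $x$ or in $x'$ gives
\begin{equation}\label{e:doe}
A^{-1}\big(\sca{m_\phi,g}-2\tau\big)\le\Nc^ng\le2A\sca{m_\phi,g}+\tau\quad\text{on }K,\text{ for }n\ge n_0 .
\end{equation}

Let now $\Fc$ be a tame family of functions with zero $m_\phi$-mean. We may assume $\Nc\Fc\subset\Fc$. Take for $\Fc^+$ the family of the functions $g^+$, $g^-$, $|g|$ with $g\in\Fc$. If $\sca{m_\phi,|g|}\ge6\tau$, then $\sca{m_\phi,g^\pm}\ge3\tau$, and both $\Nc^{n_0}g^\pm$ are at least $\tau/A$ on $K$. Hence
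\[
\sca{m_\phi,|\Nc^{n_0}g|}\le\sca{m_\phi,|g|}-\tau/A .
\]
The sequence $\sca{m_\phi,|\Nc^ng|}$ is non-increasing, so it is below $6\tau$ after a number of steps independent of $g$. Thus it tends to $0$ uniformly on $\Fc$.

The upper bound in \eqref{e:doe}, applied to $|\Nc^jg|$, now shows that $\Nc^ng\to0$ locally uniformly on $X$, uniformly on $\Fc$. By Proposition \ref{p:bound}, $|\Nc^ng|/W\lesssim e^{-cn}+1/V$, and $V$ tends to infinity at $E$. So $\|\Nc^ng\|_W\to0$ uniformly on $\Fc$.

Applied to $\Fc=\{\Nc^j1-1:j\ge0\}$, this shows that $\Nc^n1$ is a Cauchy sequence. Its limit $\rho$ satisfies $\Nc\rho=\rho$, $\sca{m_\phi,\rho}=1$, and $\rho\lesssim V^k$. By \eqref{e:LY} we have $[\rho]_\ell\lesssim\delta_\ell$, and $\rho>0$ by \eqref{e:doe} with $g=1$. For a general tame family, apply the above to the functions $g-\sca{m_\phi,g}\rho$.
\end{proof}

We define $\mu_\phi:=\rho m_\phi$ and $\mathcal Pg:=\rho^{-1}\Nc(\rho g)$. Then $\mathcal P1=1$, and for bounded Borel functions $g,h$,
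\begin{equation}\label{e:dual}
\sca{\mu_\phi,g\,(h\circ f^n)}=\sca{\mu_\phi,h\,\mathcal P^ng}.
\end{equation}
In particular, $\mu_\phi$ is an invariant probability measure with support $J$.

\subsection{Proof of Theorem \ref{t:gap}}
Let $\beta:=\max(e^{-c},e^{-\gamma\eps})$, so that $\delta_\ell\lesssim\beta^\ell$. Let $\Hc$ be the Banach space of continuous functions on $X$ with finite norm
\[
\|g\|_\Hc:=\|g\|_W+\sup_\ell\beta^{-\ell}[g]_\ell .
\]
It contains $1$ and $\rho$. By \eqref{e:prod}, multiplication by a $\gamma$-H\"older function is bounded on $\Hc$. By \eqref{e:LY},
\[
\|\Nc^ng\|_\Hc\le\beta^n\|g\|_\Hc+C\|g\|_W .
\]
The unit ball of $\Hc$ is tame. So, if $\sca{m_\phi,g}=0$ and $n$ is large, independently of $g$, Proposition \ref{p:cv} gives
\[
\|\Nc^{2n}g\|_\Hc\le C\beta^n\|g\|_\Hc+C\|\Nc^ng\|_W\le\tfrac12\|g\|_\Hc .
\]
This is the spectral gap.

Let $g$ be H\"older with $\sca{\mu_\phi,g}=0$. Decreasing $\gamma$ if necessary, we have $\rho g\in\Hc$. So $\mathcal P^ng$ is uniformly bounded and tends to $0$ exponentially fast in $L^1(\mu_\phi)$, hence also in $L^2(\mu_\phi)$. Exponential mixing follows from \eqref{e:dual}. The central limit theorem, with possibly zero variance, follows from Gordin's theorem \cite{Gor}. \qed

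\section{Properties of the equilibrium state}\label{s:prop}

\subsection{Equidistribution of preimages, mixing, and uniqueness}
Continuous functions on $\P^k$ are tame, so Proposition \ref{p:cv} gives the convergence in Theorem \ref{t:main}(2). Let $m'$ be a conformal measure with eigenvalue $\lambda'$ for which $V^k$ is integrable. By dominated convergence, for continuous $g$,
\[
(\lambda'/\lambda)^n\sca{m',g}=\sca{m',\Nc^ng}\to\sca{m_\phi,g}\sca{m',\rho}.
\]
Taking $g=1$ gives $\lambda'=\lambda$ and $\sca{m',\rho}=1$, and then $m'=m_\phi$.

For continuous $g$, the function $\rho g$ is tame, so $\mathcal P^ng\to\sca{\mu_\phi,g}$ pointwise and boundedly on $X$. As $\mathcal P$ has norm $1$ on $L^2(\mu_\phi)$, this convergence holds in $L^2(\mu_\phi)$ for every $g\in L^2(\mu_\phi)$. By \eqref{e:dual}, the system is exact, which is the K-mixing property of \cite{BD1}. Exact systems are mixing of all orders, and their natural extensions are K-automorphisms.

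In particular, $m_\phi$-almost every point is generic for $\mu_\phi$. The measure $m_\phi$ is $\lambda$-subconformal. By {\bf (H)}, {\bf (F2)}, and Proposition \ref{p:led}, $m_\phi$-almost every point is also generic for any given ergodic equilibrium state. Equilibrium states exist, and their ergodic components are equilibrium states. So $\mu_\phi$ is the unique equilibrium state. By {\bf (F2)} it is expanding.

\subsection{The Bernoulli property}
Consider the space of sequences $(y_n)_{n\ge0}$ with $y_n\in\Tc_n$ and $f(y_{n+1})=y_n$. For $x\in X$, define a probability measure on it by
\[
\Pb_x(y_n=y):=p_x(y)\rho(\pi_xy)/\rho(x).
\]
By \eqref{e:dual}, the law of $(\pi_xy_n)_n$ under $\Pb_x$ is the conditional law of $(x_{-n})_n$ under $\hat\mu_\phi$, given $x_0=x$.

\begin{lemma}\label{l:equiv}
The measures $\Pb_x$ and $\Pb_z$ are equivalent. Almost surely, $\dist(y_n,\pi_xy_n)\le e^{-\eps n}$ for all large $n$.
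\end{lemma}

\begin{proof}
By Lemma \ref{l:tail}, the event $y_n\in\Sigma_n(x)$ has probability $O(e^{-cn})$ for both measures. The Borel--Cantelli lemma gives the second assertion for both. Then $p_z(y_n)/p_x(y_n)$ almost surely stays between two positive constants, by \eqref{e:good}.

Since $\rho V\lesssim W$, the $\Pb_x$-expectation of $V(\pi_xy_n)$ is bounded in $n$. By Fatou's lemma, $\Pb_x$-almost surely $\pi_xy_n$ returns infinitely often to some compact subset of $X$. Along these times $\rho(y_n)/\rho(\pi_xy_n)\to1$. So the ratio of the $\Pb_z$- and $\Pb_x$-masses of the cylinder of order $n$ does not tend to $0$, $\Pb_x$-almost surely. On the singular part of $\Pb_x$ this ratio tends to $0$ almost everywhere, so $\Pb_x\ll\Pb_z$. The converse is symmetric.
\end{proof}

Let $\xi$ be a regular partition for $\mu_\phi$, completed by one null set. Let $Q_x$ be the law of the sequence $(\xi(\pi_xy_n))_n$ under $\Pb_x$. Then $Q:=\int Q_x\,d\mu_\phi(x)$ is the law of $(\xi(x_{-n}))_n$ under $\hat\mu_\phi$.

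For $\mu_\phi$-almost every $x$, regularity and Lemma \ref{l:equiv} give $\xi(\pi_xy_n)=\xi(y_n)$ for all large $n$, almost surely. So $Q_x$ and $Q_z$ are equivalent on the tail $\sigma$-algebra, and hence so are $Q_x$ and $Q$. By the K-property, $Q$ is trivial on the tail. Thus $Q_x=Q$ there.

By the reverse martingale theorem, the total variation of $Q_x-Q$ on the coordinates of index at least $n$ tends to $0$. So does its integral in $x$. Since $x_0$ determines $(\xi(x_j))_{j\ge0}$, the partition $\xi$ is weak Bernoulli. It therefore generates a Bernoulli factor \cite{FO}. We can take an increasing sequence of such partitions with diameters tending to $0$, and an increasing union of Bernoulli factors is Bernoulli \cite{Orn}. This proves Theorem \ref{t:main}(1).

\subsection{Equidistribution of periodic points and end of the proof of Theorem \ref{t:main}}
Set $\nu_n:=\lambda^{-n}\sum_{y\in\Per_n}e^{S_n\phi(y)}\delta_y$. The lower bound for $\nu_n$ follows the scheme of \cite{BrD1,BD1}. The upper bound needs two lemmas.

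\begin{lemma}\label{l:per}
Let $\gamma>0$ and let $\eta$ be small enough. For $x\in\Per_n$, the ball $B_n(x,\eta)$ contains at most $Ce^{\gamma n}$ points of $\Per_n$. Moreover, let $K$ be closed and $\tau>0$. The points whose orbit spends a proportion of time at least $\mu_\phi(K)+\tau$ in $K$ have total $\nu_n$-mass tending to $0$.
\end{lemma}

\begin{proof}
In the affine chart centred at $x$, let $F:=f^n-\mathrm{id}$ on $B_n(x,4\eta)$. Its $\mathcal C^2$ norm is at most $e^{Cn}$. At a point $y\in\Per_n\cap B_n(x,\eta)$, we have $\|(DF)^{-1}\|\le\exp(Ce^{\sqrt n})$. By the inverse function theorem, for large $n$ these points have pairwise disjoint neighbourhoods in $B_n(x,2\eta)$ whose images contain the ball of radius $r=\exp(-C'e^{\sqrt n})$ around $0$. Lemma \ref{l:count}, with $\gamma/2$, gives the first assertion.

With \eqref{e:sep}, we deduce that $\sum_{y\in\Per_n}e^{S_n\psi(y)}\le e^{n(P(\psi)+o(1))}$ for every weight $\psi$. Choose a continuous $h\ge1_K$ with $\sca{\mu_\phi,h}<\mu_\phi(K)+\tau/2$. By {\bf (F1)} and uniqueness, the equilibrium states of $\phi+sh$ tend to $\mu_\phi$ as $s\to0$. So $P(\phi+sh)\le P(\phi)+s(\mu_\phi(K)+\tau/2)$ for small $s>0$. Taking $\psi=\phi+sh$, we see that the mass in question is at most $e^{n(-s\tau/2+o(1))}$.
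\end{proof}

Fix $0<\alpha\le c_0/8$ such that {\bf (F6)} holds for $\mu_\phi$. Given $\eta>0$, an inverse branch $g$ of $f^n$ on a ball $B$ is called \emph{small} if
\[
\diam f^{n-j}(g(B))\le\eta e^{-\alpha j}\qquad\text{for }0\le j\le n .
\]
Let $\Rc_{n,r}$ be the set of $y$ for which $f^n$ has a small inverse branch on $B(f^ny,r)$ sending $f^ny$ to $y$. We use two classical facts, see \cite[Sec.\,1.4]{DS1}.

\smallskip\noindent
{\bf (F7)} If a holomorphic map from a disc to $\P^k$ has small area $A$, the image of the concentric disc of half the radius has diameter $O(\sqrt A)$ \cite{BrD2}.

\smallskip\noindent
{\bf (F8)} Suppose that a holomorphic germ at $0\in\C^k$ extends, with modulus at most $M$, to the discs of radius $r$ in a set of lines through $0$ of probability at least $1/2$. Then it extends, with modulus at most $M$, to the ball of radius $c_kr$, where $c_k>0$ depends only on $k$ \cite{SW}.

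\begin{lemma}\label{l:death}
There is $0<\kappa<1/8$ with the following property. Let $\eta>0$, let $r$ be small, and let $\ell$ be large enough. There are sets $D_j$, $j\ge\ell$, each a union of at most $e^{j(h_*+4\alpha)}$ balls $B_j(\cdot,2\eta)$, such that for $n\geq\ell$: if $f^{n-\ell}y\in\Rc_{\ell,r}$ and $y\notin\Rc_{n,\kappa r}$, then $f^{n-j}y\in D_j$ for some $\ell\le j<n$.
\end{lemma}

\begin{proof}
Take $\kappa:=\min(c_k,1)/20$ and a finite $\kappa r$-dense set of points $a\notin PC_f$. A line $L$ through $a$ is \emph{admissible} for $b\in f^{-j}(a)$ if the disc $L\cap B(a,r/2)$ lifts by $f^j$ to a disc through $b$ avoiding the critical set of $f^j$. It is \emph{lost} at $b\in f^{-j-1}(a)$ if it is admissible for $f(b)$, and either it is not admissible for $b$ or the lift through $b$ has area more than $e^{-3\alpha j}$.

Fix $L$. In the first case, the lift through $f(b)$ meets the hypersurface $f(C_f)$. The lifts of a given order are disjoint. The curve $f^{-j}(L)$ has degree $d^{(k-1)j}$, and none of its components lies in $f(C_f)$. By B\'ezout's theorem and by comparing areas, $L$ is lost at no more than $Cd^{(k-1)j}e^{3\alpha j}$ points $b$.

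Call $b\in f^{-j-1}(a)$ \emph{bad} if the lines lost at $b$ have probability more than $j^{-2}$. There are at most $Cj^2d^{(k-1)j}e^{3\alpha j}$ bad points. Let $D_j$ be the union of the balls $B_j(f(b),2\eta)$ over all $a$ and all these bad points. For $\ell$ large, the number of balls is as required.

Let $y$ be as in the statement. Choose $a$ within $\kappa r$ of $f^ny$, and set $B:=B(a,2\kappa r)$. Let $U_j$ be the component of $f^{-j}(B)$ containing $f^{n-j}y$. Choose $b_n\in U_n\cap f^{-n}(a)$ and set $b_j:=f^{n-j}b_n\in U_j$. Since $f^{n-\ell}y\in\Rc_{\ell,r}$, every line is admissible for $b_\ell$, and $\diam U_j\le\eta e^{-\alpha j}$ for $j\le\ell$.

Suppose that $j>\ell$ and that $b_{\ell+1},\dots,b_j$ are not bad. Then, with probability at least $1-\sum_{i\ge\ell}i^{-2}\ge1/2$, a line is admissible for $b_j$ with a lift of area at most $e^{-3\alpha(j-1)}$. By {\bf (F7)} and {\bf (F8)}, the inverse germ sending $a$ to $b_j$ extends to $B$. Its image is $U_j$, and $\diam U_j\le Ce^{-3\alpha j/2}\le\eta e^{-\alpha j}$ for $\ell$ large.

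As $y\notin\Rc_{n,\kappa r}$, there is therefore a first bad point $b_{j+1}$, with $\ell\le j<n$. The bounds on $U_0,\dots,U_j$ give $f^{n-j}y\in B_j(b_j,2\eta)\subset D_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(3)]
Fix a continuous test function $h$ and a small $\tau>0$. Set $\gamma:=c_0\tau/24$. Choose $\eta$ such that Lemma \ref{l:per} holds with $8\eta$, and
\[
m(\phi,4\eta)\le\gamma,\qquad\sum_{j\ge0}m(\phi,\eta e^{-\alpha j})\le\tau .
\]
By {\bf (F6)}, there are $r>0$ and a set $G$ with $\hat\mu_\phi(G)\ge1-\tau$ such that $x_{-n}\in\Rc_{n,2r}$ for all $\hat x\in G$ and all $n$.

By the Besicovitch covering theorem, there are finitely many disjoint balls $B^i\subset X$ centred on $J$, of radius less than $\kappa r/2$ and total $\mu_\phi$-mass at least $1-\tau$, on which $h$ and $\log\rho$ oscillate by at most $\tau$. Choose open balls $\tilde B^i\Subset B^i$ with $\mu_\phi(\tilde B^i)\ge(1-\tau)\mu_\phi(B^i)$.

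\smallskip\noindent
{\bf Step 1: fixed points of small branches.}
Consider the small inverse branches $g$ of $f^n$ on $B^i$ whose image meets $\tilde B^i$. For large $n$ we have $g(B^i)\Subset B^i$, so $g$ has a unique fixed point $y_g$, which attracts $B^i$. It belongs to $J$. By Cauchy's estimates, all eigenvalues of $Df^n$ at $y_g$ have modulus at least $2$. Let $Y_n^i\subset\Per_n$ be the set of these points, and $Y_n:=\bigcup_iY^i_n$. Since $\Nc^*m_\phi=m_\phi$,
\[
\mu_\phi(g(B^i))=\int_{B^i}\lambda^{-n}e^{S_n\phi\circ g}\,\frac{\rho\circ g}\rho\,d\mu_\phi ,
\]
and this equals $\nu_n(\{y_g\})\mu_\phi(B^i)$ up to a factor between $e^{-2\tau}$ and $e^{2\tau}$. The sets $g(B^i)$ are disjoint, and
\[
\hat\mu_\phi\big(G\cap\{x_0\in B^i\}\cap\{x_{-n}\in\tilde B^i\}\big)\le\sum_g\mu_\phi(g(B^i))\le\mu_\phi\big(B^i\cap f^{-n}(B^i)\big).
\]
By mixing, it follows that
\[
e^{-2\tau}(1-\tau)\,\hat\mu_\phi(G\cap\{x_0\in B^i\})-o(1)\le\nu_n(Y_n^i)\le e^{2\tau}\mu_\phi(B^i)+o(1).
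\]
Hence $\sum_i|\nu_n(Y^i_n)-\mu_\phi(B^i)|\le O(\tau)+o(1)$. Both assertions of (3) will follow once we show that $\nu_n(\P^k)\le(1-6\tau)^{-1}\nu_n(Y_n)+o(1)$.

\smallskip\noindent
{\bf Step 2: singular arcs.}
Take $\ell$ large and $D_j$ as in Lemma \ref{l:death}. For $y\in\Per_n$, write $y_i:=f^iy$ for $i\in\mathbb Z/n\mathbb Z$. If $y_{i-j}\in D_j$ with $\ell\le j<n$, we call $\{i-j,\dots,i-1\}$ a \emph{singular arc}. We claim that the points whose singular arcs cover at least $\tau n$ indices have $\nu_n$-mass $o(1)$.

By Vitali's lemma, such a point has disjoint singular arcs of total length at least $\tau n/3$. Up to a rotation of the cycle, which costs a factor $n$, these arcs and the gaps between them cut $\{0,\dots,n-1\}$ into at most $2n/\ell+1$ intervals. The number of such patterns is at most $e^{n\vartheta(\ell)}$ for large $n$, with $\vartheta(\ell)\to0$ as $\ell\to\infty$.

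Fix a pattern. For each interval, of length $j$, choose a maximal $(j,4\eta)$-separated subset of $\P^k$ if the interval is a gap, and of $D_j$ if it is an arc. By \eqref{e:sep}, the sum of $\lambda^{-j}e^{S_j\phi}$ over this set is at most $C_1e^{\gamma j}$ for a gap. For an arc the set has at most $e^{j(h_*+4\alpha)}$ points. So H\"older's inequality, \eqref{e:sep} for $t\phi$, and \eqref{e:gap} bound the sum by $C_1e^{(\gamma-c_0/2)j}$. Here $C_1\geq1$ does not depend on $\ell$.

On each interval, a periodic point with this pattern is $4\eta$-shadowed by a point of the chosen set. The periodic points with the same shadowing points lie in one ball $B_n(\cdot,8\eta)$ centred at one of them, so there are at most $Ce^{\gamma n}$ of them. Replacing $S_n\phi$ by the sums along the shadowing orbits costs a factor $e^{\gamma n}$. The mass in the claim is therefore at most
\[
Cn\,e^{n\vartheta(\ell)}\,C_1^{2n/\ell+1}\,e^{3\gamma n-c_0\tau n/6}.
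\]
Since $3\gamma<c_0\tau/6$, this tends to $0$ if $\ell$ is large enough.

\smallskip\noindent
{\bf Step 3: conclusion.}
The set $K_1:=\P^k\setminus\bigcup_i\tilde B^i$ has $\mu_\phi$-measure at most $2\tau$. The interior of $\Rc_{\ell,r}$ contains $\Rc_{\ell,2r}$, so its complement $K_2$ has measure at most $\tau$. By Lemma \ref{l:per} and Step 2, after discarding cycles of total mass $o(1)$, every cycle has at least $(1-6\tau)n$ indices $i$ such that $y_i\notin K_1$, $y_{i-\ell}\notin K_2$, and $i-1$ lies in no singular arc. For these indices, Lemma \ref{l:death} gives $y_i\in\Rc_{n,\kappa r}$, and hence $y_i\in Y_n$. All points of a cycle have the same $\nu_n$-mass, so $(1-6\tau)\nu_n(\P^k)\le\nu_n(Y_n)+o(1)$. This completes the proof of Theorem \ref{t:main}.
\end{proof}

\section{Examples}\label{s:ex}

\begin{proof}[Proof of Proposition \ref{p:sharp}]
For (1) and (2), let $f=[z_0^d:\dots:z_k^d]$. Let $\phi$ be smooth with $0\le\phi\le\log d$ and $\phi=0$ on the torus $J$. By {\bf (F2)}, we have $P(\phi)=k\log d$, and $\mu$ is an equilibrium state.

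For (1), take $\phi=\log d$ on the hyperplane $\{z_0=0\}$. The measure of maximal entropy of the restriction of $f$ to this hyperplane is a second equilibrium state. Every equilibrium state has entropy at least $P(\phi)-\max\phi=h_*$.

For (2), take $\max\phi<\log d$ as small as desired, and $\phi(a)>0$ at the totally invariant point $a=[1:0:\dots:0]$. Then $\delta_a$ is a conformal measure different from $m_\phi$. Since $\phi\ge0$ and $\lambda=d^k$, we have $\rho\ge1$. The equation $\Nc\rho=\rho$ gives $\liminf_{x\to a}\rho(x)\ge e^{\phi(a)}\liminf_{x\to a}\rho(x)$. So $\rho$ tends to infinity at $a$.

For (3), we adapt Hofbauer's example \cite{Hof}. Let $D:=d^k$ and consider the map $(z_1^d+w,\dots,z_k^d+w)$ with $|w|$ large. There is a polydisc $U$ whose preimage consists of $D$ domains with disjoint closures in $U$, each mapped biholomorphically onto $U$. This persists under perturbation, and {\bf (A)} is generic \cite{DS2,BD1}. So we can take $f$ with this property and satisfying {\bf (A)}. Then $f_{|J}$ is conjugate to the full shift on $\{0,\dots,D-1\}$.

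For $x\in J$, let $N(x)\in\mathbb N\cup\{\infty\}$ be the number of non-zero symbols before the first $0$. With $b:=2(D-1)$, define
\[
\phi(x):=a_{N(x)},\qquad a_n:=\log\frac{n+b}{n+b+3},\qquad a_\infty:=0 .
\]
If $x,x'\in J$ have exactly their first $n$ symbols in common, then $|\phi(x)-\phi(x')|\le3/(n+b)$ and $\dist(x,x')\ge C^{-n-1}$. So $\phi$ is $\log^1$-continuous on $J$. By McShane's formula, it extends to a $\log^1$-continuous weight on $\P^k$ with the same bounds. For large $d$ we have $\Omega(\phi)=\log(1+3/b)<\min(\tau,\log d)$. So all equilibrium states are supported on $J$, by {\bf (F2)}. Set
\[
u_n:=e^{a_0+\dots+a_n}=\frac{b(b+1)(b+2)}{(n+b+1)(n+b+2)(n+b+3)}.
\]
Then $\sum_{n\ge0}u_n=b/2=D-1$ and $\sum nu_n<\infty$.

An ergodic measure which does not see the symbol $0$ satisfies $\Ent(\nu)+\sca{\nu,\phi}\le\log(D-1)$, with equality for the uniform Bernoulli measure on the non-zero symbols.

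For the other ergodic measures, cut the two-sided sequences after each $0$. To a block made of $n$ non-zero symbols followed by $0$, assign the number $p:=u_n(D-1)^{-n-1}$. These numbers form a probability vector, and the Birkhoff sum of $\phi-\log(D-1)$ along the block is $\log p$. By the formulas of Abramov and Kac, $\Ent(\nu)+\sca{\nu,\phi}-\log(D-1)$ is a positive multiple of the entropy of the block process plus the mean of $\log p$. This is at most $0$, and it vanishes when the blocks are independent with law $p$. That law has finite mean length, so it defines an ergodic probability measure. Hence $P(\phi)=\log(D-1)$, and there are two ergodic equilibrium states.
\end{proof}

\end{document}
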